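\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\def\RR{{\mathbb R}} \def\ZZ{{\mathbb Z}} \def\SS{{\mathbb S}}
\def\cB{{\cal B}} \def\cC{{\cal C}} \def\cK{{\cal K}} \def\cN{{\cal N}}
\def\cO{{\cal O}} \def\cR{{\cal R}} \def\cU{{\cal U}} \def\cV{{\cal V}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\df}[1]{\textbf{\emph{#1}}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{clai}{Claim}
\newtheorem{ques}{Question}
\newenvironment{demo}[1][Proof]{\noindent{\bf #1: }}{\hfill$\Box$\medskip}

\title{Multipliers and conjugacy classes of $C^1$-actions\\ in dimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\footnotesize\noindent{\bf Abstract:} {\it
Consider two topologically conjugate $C^1$-actions of a countable group on the segment or on
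the circle. We prove that the first one can be brought arbitrarily $C^1$-close to the second,
by $C^1$ changes of coordinates tending to the given conjugacy, if and only if corresponding
fixed points have the same \emph{\textbf{multipliers}}. Nothing is assumed on the group or on
its dynamics. When the multipliers differ, they give the exact distance which remains.

For minimal actions on the circle, this tells which actions are limits of conjugates of which,
and we also determine the derivative cocycles which occur. We deduce that two topologically
conjugate minimal $C^1$-actions of a finitely generated group are always joined by a path of
$C^1$-actions. We also deduce a $C^1$-generic answer to two questions of Ghys and Sullivan, for
every countable group: minimal actions are ergodic, and exceptional minimal sets have zero
measure.}}
\vskip 5mm

\section{Introduction}
\subsection{Limits of conjugates and multipliers}

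In the whole paper, $M$ is the segment $[0,1]$ or the circle $\SS^1=\RR/\ZZ$, $G$ is a countable
group, and all maps preserve the orientation. A \df{$C^1$-action} is a morphism
$\rho\colon G\to Diff^1_+(M)$. These actions form a Polish space $\cR(G,M)$, for the topology of
$C^1$-convergence of each $\rho(g)$. The \df{conjugates} of $\rho$ are the actions
$h\rho h^{-1}$ with $h\in Diff^1_+(M)$.

Bonatti and Farinelli \cite{BF} studied the actions on the segment whose conjugates accumulate on
the trivial action. These are the actions that one finds inside centralizers of
$C^1$-contractions of the half line. A hyperbolic fixed point is an obstruction, because its
multiplier survives every conjugacy, and \cite[Question 4]{BF} asks if there is any other. This
is the first case of a general problem.

\begin{ques}\label{q.limit}
When is a $C^1$-action a limit of conjugates of another one?
\end{ques}

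Farinelli \cite{Fa} studied this for one diffeomorphism of the segment, and Bonatti and Guelman
\cite{BG} for one circle diffeomorphism with irrational rotation number. Navas \cite{Na1} brought
actions of nilpotent groups close to rotations. For groups of subexponential growth, Kim, Matte
Bon, de la Salle and Triestino \cite{KMST} did the same after blowing up orbits. See \cite{EN}
for a recent account. In all these works the orbits grow slowly. They say nothing on actions with
crossings, such as those of Fuchsian groups, of Thompson's groups, or of typical pairs of
diffeomorphisms.

\begin{defi}
A \df{semi-conjugacy} from $\rho_0$ to $\rho_1$ is a continuous monotone surjection
$\phi\colon M\to M$, of degree one if $M=\SS^1$, such that $\phi\circ\rho_0(g)=\rho_1(g)\circ\phi$
for all $g$. It \df{preserves the multipliers} if
\[ \rho_0(g)(x)=x\quad\Longrightarrow\quad D\rho_0(g)(x)=D\rho_1(g)(\phi(x)). \]
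\end{defi}

Our main result holds for all groups and all dynamics.

\begin{theo}\label{t.main}
Let $\phi$ be a semi-conjugacy (for instance a topological conjugacy) from a $C^1$-action
$\rho_0$ to a $C^1$-action $\rho_1$. The following are equivalent:
\begin{enumerate}
\item $\phi$ preserves the multipliers;
\item there are $h_n\in Diff^1_+(M)$ such that $h_n\to\phi$ uniformly and
$h_n\rho_0h_n^{-1}\to\rho_1$ in $\cR(G,M)$;
\item there is a $C^1$-continuous path $h_t\in Diff^1_+(M)$, $t\in[1,+\infty)$, with the same two
properties as $t\to+\infty$.
\end{enumerate}
\end{theo}

It comes from an exact formula. The letter $S$ will always denote a finite symmetric subset of
$G$, and $|g|_S$ the word length in $\langle S\rangle$. We set
\[ \Delta_S(\phi)=\sup\frac{|\log D\rho_1(g)(\phi(x))-\log D\rho_0(g)(x)|}{|g|_S}, \]
where $g\in\langle S\rangle\setminus\{1\}$ and $x$ is a fixed point of $\rho_0(g)$. The supremum
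of the empty set is $0$.

\begin{theo}\label{t.distance}
For every semi-conjugacy $\phi$ from $\rho_0$ to $\rho_1$ and every $S$,
\[ \liminf_{h\to\phi}\ \max_{s\in S}\
\bigl\|\log D(h\rho_0(s)h^{-1})-\log D\rho_1(s)\bigr\|_\infty=\Delta_S(\phi), \]
where $h\in Diff^1_+(M)$ tends to $\phi$ uniformly.
\end{theo}

This answers Question~\ref{q.limit} completely when the limit is minimal.

\begin{coro}\label{c.minimal}
A minimal $C^1$-action $\rho_1$ on the circle is a limit of conjugates of $\rho_0$ if and only if
some semi-conjugacy from $\rho_0$ to $\rho_1$ preserves the multipliers. In particular, two
minimal actions have conjugacy classes with the same closure if and only if they are conjugate by
a homeomorphism preserving the multipliers.
\end{coro}

\subsection{Realisation results}

Fix an action $\tau$ of $G$ on $M$ by homeomorphisms, written $gx$. A \df{$C^1$-structure} on
$\tau$ is a homeomorphism $\phi$ of $M$ such that $\phi\tau\phi^{-1}$ is a $C^1$-action.

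\begin{ques}
Does $\tau$ admit $C^1$-structures, and with which multipliers?
\end{ques}

A \df{cocycle} is a continuous function $c\colon G\times M\to\RR$ with
$c(gg',x)=c(g,g'x)+c(g',x)$. A function $\psi\in C(M)$ gives the cocycle
$\delta\psi(g,x)=\psi(gx)-\psi(x)$, and a $C^1$-structure gives
$c_\phi(g,x)=\log D(\phi\tau(g)\phi^{-1})(\phi(x))$. We write
\[ \|c\|_S=\max_{s\in S,\ x\in M}|c(s,x)|,\qquad [c]_S=\inf_{\psi\in C(M)}\|c-\delta\psi\|_S. \]
Two cocycles are \df{equivalent} if $[c-c']_S=0$ for every $S$. They then agree at each pair
$(g,x)$ with $gx=x$. Conversely, two $C^1$-structures with the same multipliers have equivalent
cocycles (Proposition~\ref{p.livsic}). A cocycle is \df{realisable} if it is equivalent to some
$c_\phi$.

\begin{defi}
A finite measure $\nu$ on $M$ is \df{$(c,S,\eta)$-conformal} if
\[ e^{-\eta}\int_Ee^{c(s,x)}\,d\nu(x)\le\nu(sE)\le e^{\eta}\int_Ee^{c(s,x)}\,d\nu(x) \]
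for every $s\in S$ and every Borel set $E$. It is \df{$c$-conformal} if this holds with $\eta=0$
for every $S$.
\end{defi}

\begin{theo}\label{t.realisation}
Let $c$ be a cocycle over $\tau$.
\begin{enumerate}
\item It is realisable if and only if, for every $S$ and every $\eta>0$, there is a
$(c,S,\eta)$-conformal probability measure without atoms and with full support.
\item If $\tau$ is a minimal action on the circle, $c$ is realisable if and only if there is a
$c$-conformal probability measure, with or without atoms.
\end{enumerate}
\end{theo}

Thus the $C^1$-structures on a minimal action, up to limits of conjugacies, correspond
bijectively to the equivalence classes of cocycles having a conformal probability measure.

\subsection{Paths of actions and generic actions}

The relations of a group usually prevent one from perturbing its actions. The results above
provide perturbations which respect all relations. We give two applications.

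\begin{theo}\label{t.path}
Let $G$ be finitely generated. Two topologically conjugate minimal $C^1$-actions of $G$ on the
circle are joined by a continuous path in $\cR(G,\SS^1)$, all of whose points are topologically
conjugate to them.
\end{theo}

No assumption is made here on the multipliers. For paths of actions of abelian groups, see
\cite{BG,Na1}.

An action on the circle without finite orbit has a unique minimal set, which is contained in the
closure of every orbit. This set is the circle or a Cantor set \cite[Proposition 5.6]{Gh}. For
finitely generated groups of class $C^2$, Ghys and Sullivan asked if the action is ergodic for
the Lebesgue measure in the first case, and if the Cantor set has zero measure in the second
\cite[Questions 14 and 17]{Na2}. Both statements fail in class $C^1$, see for instance
\cite{KM,Bo}. We show that they hold $C^1$-generically, whatever the group.

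Let us say that a $C^1$-action $\rho$ on the circle is \df{regular} in the two following cases:
\begin{itemize}
\item it is minimal, and the Lebesgue measure is the only probability measure conformal for the
cocycle $\log D\rho$;
\item it has a minimal Cantor set of zero Lebesgue measure.
\end{itemize}
In the first case $\rho$ is ergodic, since the restriction of the Lebesgue measure to an
invariant set is conformal.

\begin{theo}\label{t.generic}
For every countable group $G$, there is a residual subset of $\cR(G,\SS^1)$ in which every action
without finite orbit is regular. Moreover, every $C^1$-action without finite orbit is a limit of
regular actions which are conjugate to it by homeomorphisms preserving the multipliers.
\end{theo}

For $C^1$ expanding maps, which can be perturbed freely, generic ergodicity is due to Quas
\cite{Qu}.

\subsection{Examples and limitations}

The limit in Theorem~\ref{t.main} cannot be replaced by an exact $C^1$-conjugacy: compare an
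irrational rotation with the minimal non-ergodic diffeomorphisms of \cite{KM}. This contrasts with
$C^2$ expanding maps, whose multipliers determine the smooth conjugacy class \cite{SS}.

Let $PSL(2,\ZZ)$ act on the projective line, with derivative cocycle $c$ for the angular metric.
Give mass $\|v\|^{-2t}$ to the direction of each primitive vector $v\in\ZZ^2$. For $t>1$ this
measure is finite and $tc$-conformal. By Theorem~\ref{t.realisation}, a topological conjugacy can
raise all the multipliers to the power $t$ while keeping the action of class $C^1$.

The case without hyperbolicity is a degenerate by-product. Remark~\ref{r.trivial} covers the
question of \cite{BF} for countable groups. The case $c=0$ of Theorem~\ref{t.realisation} smooths
the actions whose Lipschitz constants can be made close to $1$, such as those of finitely
generated groups of subexponential growth \cite[Th\'eor\`eme A]{Na1} (compare \cite{KMST}).

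A limit of conjugates which is not minimal need not come from a continuous semi-conjugacy. We do
not classify such limits.

\subsection{Sketch of proof}

As in \cite[Section 2]{BF}, where the idea is credited to Navas, we look for $\log Dh$ as an
almost solution of a cohomological equation. Section~\ref{s.cohomological} shows that the
multipliers are the only obstruction, by a closing argument in the spirit of \cite{Ka,DKN,HL}.
When the target is the trivial action, nothing more is needed. In general, the diffeomorphism $h$
so obtained has no reason to be near $\phi$, and the conjugate action has the right derivatives
at the wrong places.

We must therefore multiply $Dh$ by an almost invariant function, in such a way that $Dh\,dx$
becomes close to the measure $d\phi$, which is usually singular. This is done in
Section~\ref{s.conformal}, with a truncated maximal function. All the theorems above rest on that
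step.

\section{The cohomological equation}\label{s.cohomological}

\subsection{Almost solutions}

We fix an action by homeomorphisms and a set $S$. A word $w=s_n\cdots s_1$ in $S$ has length
$|w|=n$, and we also write $w$ for the element of $G$ that it represents. Subintervals of $M$ are
called arcs, and $|I|$ is the length of $I$.

\begin{rema}\label{r.conformal}
\begin{enumerate}
\item If $\nu$ is $(c,S,\eta)$-conformal, then $e^\psi\nu$ is $(c+\delta\psi,S,\eta)$-conformal,
and $\nu$ is $(c',S,\eta+\|c-c'\|_S)$-conformal for every cocycle $c'$.
\item Being $(c,S,\eta)$-conformal can be tested on non-negative continuous functions. It is
therefore preserved by weak limits, and it is clearly preserved by sums.
\item Let $\nu$ be a probability measure without atoms and with full support, and $\phi$ a
homeomorphism with $\phi_*\nu=\Leb$. Then $\nu$ is $c$-conformal if and only if $\phi$ is a
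$C^1$-structure with $c_\phi=c$.
\end{enumerate}
\end{rema}

Given a cocycle $c$ and $\theta>0$, we consider the following condition on a function
$f\colon M\to[0,+\infty]$:
\begin{equation}\tag{$K_{c,\theta}$}
f(sx)\ge e^{c(s,x)-\theta}f(x)\quad\mbox{for all }s\in S.
\end{equation}
It is stable under sums, positive multiples, maxima and minima. Constants satisfy it if
$\theta\ge\|c\|_S$. A positive continuous $f$ satisfies it everywhere if and only if
$\|c-\delta\log f\|_S\le\theta$: the second inequality is obtained by applying it to $s^{-1}$ at
the point $sx$.

The next formula is classical in ergodic optimization.

\begin{lemm}\label{l.inf}
Assume that $\max\{c(w,x):|w|=n,\ x\in M\}-\theta n\to-\infty$. For a bounded function $v$, set
\[ Qv(x)=\inf_w\bigl(v(wx)-c(w,x)+\theta|w|\bigr), \]
the empty word being allowed. Then $e^{Qv}$ satisfies $(K_{c,\theta})$ everywhere. The infimum can
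be restricted to a finite set of words which depends only on a bound for $|v|$. In particular,
$Qv$ is continuous if $v$ is.
\end{lemm}
\begin{demo}
Long words give larger values than the empty word. Restricting the infimum to the words $ws$ gives
$Qv(x)\le Qv(sx)-c(s,x)+\theta$.
\end{demo}

\begin{coro}\label{c.continuous}
Let $\theta>\|c\|_S$, and let $\nu$ be a finite measure whose null sets are preserved by $S$. Let
$f$ be a Borel function, bounded away from $0$ and $\infty$, which satisfies $(K_{c,\theta})$
$\nu$-almost everywhere. Then $f$ is a limit in $L^1(\nu)$ of positive continuous functions
satisfying $(K_{c,\theta})$ everywhere.
\end{coro}
\begin{demo}
Put $u=\log f$. Iterating $(K_{c,\theta})$ along words shows that $Qu=u$ almost everywhere. Choose
continuous functions $v_n\to u$ almost everywhere, with $|v_n|\le\sup|u|$. Then
$|Qv_n|\le\sup|u|$. Since only finitely many words matter, $Qv_n\to Qu$ almost everywhere. The
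functions $e^{Qv_n}$ are as required.
\end{demo}

\subsection{Multipliers and coboundaries}

Let $\phi$ be a semi-conjugacy from $\rho_0$ to $\rho_1$. We write $gx=\rho_0(g)(x)$ and use the
following cocycles over $\rho_0$:
\begin{equation}\label{e.cocycles}
c_0(g,x)=\log D\rho_0(g)(x),\qquad c_1(g,x)=\log D\rho_1(g)(\phi(x)),\qquad c=c_1-c_0.
\end{equation}

\begin{prop}\label{p.livsic}
For every $S$ one has $[c]_S=\Delta_S(\phi)$.
\end{prop}
\begin{demo}
Write $\Delta=\Delta_S(\phi)$. If $gx=x$, then
$|c(g,x)|=|(c-\delta\psi)(g,x)|\le|g|_S\|c-\delta\psi\|_S$ for every $\psi$. Hence
$\Delta\le[c]_S$. For the converse it is enough to prove that
\begin{equation}\label{e.growth}
\limsup_{n\to\infty}\frac1n\max\{c(w,x):|w|=n,\ x\in M\}\le\Delta .
\end{equation}
Indeed, Lemma~\ref{l.inf} with $v=0$ then gives $[c]_S\le\theta$ for every $\theta>\Delta$.

Consider the homeomorphism $F(\omega,x)=((\omega_{i+1})_i,\omega_0x)$ of $S^\ZZ\times M$. For an
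ergodic $F$-invariant probability measure $m$, put $\lambda_j=\int c_j(\omega_0,x)\,dm$,
$j=0,1$. If \eqref{e.growth} fails, take a weak limit of measures equidistributed on orbit
segments realising the maximum, and then an ergodic component. This gives $m$ with
$\lambda_1-\lambda_0>\Delta$. So we have to show that $|\lambda_1-\lambda_0|\le\Delta$ for every
ergodic $m$.

We may assume $(\lambda_0,\lambda_1)\ne(0,0)$. The involution
$(\omega,x)\mapsto((\omega_{-1-i}^{-1})_i,x)$ conjugates $F$ to $F^{-1}$ and changes the signs of
both $\lambda_j$. We may thus assume that either $\lambda_0<0$, or $\lambda_0=0$ and
$\lambda_1<0$. Write $w_n=\omega_{n-1}\cdots\omega_0$. Almost every $(\omega,x)$ is
\emph{typical} in the following sense: $c_j(w_n,x)/n\to\lambda_j$ for $j=0,1$, and $x$ is a limit
of a subsequence of $(w_nx)$.

\begin{clai}\label{cl.closing}
Let $(\omega,x)$ be typical. Assume that a compact arc $K\ni x$ satisfies
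$\frac1n\sum_{i<n}|w_iK|\to0$, and $w_nK\subset K$ for infinitely many $n$. Then
$|\lambda_1-\lambda_0|\le\Delta$.
\end{clai}
\begin{demo}
For these $n$, the map $w_n$ has a fixed point $p_n\in K$, and $|c(w_n,p_n)|\le\Delta n$. By
uniform continuity of the functions $c(s,\cdot)$, one has
$c(w_n,p_n)=c(w_n,x)+o(n)=n(\lambda_1-\lambda_0)+o(n)$.
\end{demo}

\begin{clai}\label{cl.stable}
Let $\rho$ be a $C^1$-action and assume $\frac1n\log D\rho(w_n)(y)\to\lambda<0$. Then
$|\rho(w_n)J|\to0$ for every small enough compact arc $J$ which is a neighborhood of $y$ in $M$.
\end{clai}
\begin{demo}
Take $0<\varepsilon<|\lambda|/2$ and $C\ge1$ with $D\rho(w_n)(y)\le Ce^{(\lambda+\varepsilon)n}$
for all $n$. Take $r>0$ such that each $\log D\rho(s)$ varies by at most $\varepsilon$ on arcs of
length $r$. If $|J|\le r/C$, induction gives
$|\rho(w_n)J|\le Ce^{(\lambda+2\varepsilon)n}|J|\le r$.
\end{demo}

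Assume first that $\lambda_0<0$. Take a typical $(\omega,x)$, and let $K$ be given by
Claim~\ref{cl.stable} for $\rho_0$ at $x$. By recurrence, $w_nK\subset K$ for infinitely many $n$,
and Claim~\ref{cl.closing} concludes.

Assume now that $\lambda_0=0$ and $\lambda_1<0$. Let $Z$ be the countable set of points $q$ such
that $\phi^{-1}(q)$ is a non-degenerate arc. There are two cases.

\emph{The set $S^\ZZ\times\phi^{-1}(q)$ has positive measure for some $q\in Z$.} Take a typical
$(\omega,x)$ in this set which returns to it infinitely often. At the return times $n$, the map
$w_n$ preserves the arc $\phi^{-1}(q)$. It has in this arc a fixed point $p_n$ with derivative at
least $1$: if the left endpoint has derivative less than $1$, take the next fixed point. Then
\[ -\Delta n\le c(w_n,p_n)\le c_1(w_n,p_n)=c_1(w_n,x)=n\lambda_1+o(n), \]
so that $|\lambda_1|\le\Delta$.

\emph{The set $S^\ZZ\times\phi^{-1}(Z)$ has zero measure.} Let $\kappa_k(x)$ be the length of the
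preimage by $\phi$ of the closed ball of radius $1/k$ around $\phi(x)$. Then $\kappa_k\to0$ almost
everywhere, so $\int\kappa_k\,dm\to0$. Take a typical $(\omega,x)$ which also satisfies Birkhoff's
theorem for every $\kappa_k$. Let $J$ be given by Claim~\ref{cl.stable} for $\rho_1$ at $\phi(x)$,
and put $K=\phi^{-1}(J)$. For each $k$ we have $|w_iK|\le\kappa_k(w_ix)$ for large $i$. Hence
$\frac1n\sum_{i<n}|w_iK|\to0$. By recurrence $\rho_1(w_n)J\subset J$, and therefore
$w_nK\subset K$, for infinitely many $n$. Claim~\ref{cl.closing} concludes.
\end{demo}

\begin{rema}\label{r.trivial}
The proof also applies with $c_1=0$, and then only the case $\lambda_0<0$ occurs. If $\rho_0$ has
no hyperbolic fixed point, we get $[c_0]_S=0$ for every $S$. On the segment, this means that
conjugates of $\rho_0$ tend to the trivial action.
\end{rema}

\section{Approximation of one conformal measure by another}\label{s.conformal}

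In this section, $G$ acts by homeomorphisms and $a,b$ are two cocycles. We prove the main
technical statement of the paper.

\begin{prop}\label{p.approx}
Let $\eta\ge0$. Let $\nu$ be an $(a,S,\eta)$-conformal measure with full support, and $\mu$ a
$(b,S,\eta)$-conformal measure. If $M=[0,1]$, assume that $\mu$ has no atoms. Then, for every
$\theta>\max(\|b-a\|_S,2\eta)$, there are $u_n\in C(M)$ such that
\[ \|b-a-\delta u_n\|_S\le\theta\qquad\mbox{and}\qquad e^{u_n}\nu\to\mu\ \mbox{ weakly.} \]
\end{prop}

\subsection{Recovering a singular measure from its maximal function}

For a finite measure $\sigma$ on $M$, set
\[ \sigma^*(x)=\sup_{y>x}\frac{\sigma((x,y])}{y-x}. \]
Here $\sigma$ is lifted periodically to $\RR$ if $M=\SS^1$, and extended by zero if $M=[0,1]$. The
next lemma is a form of F.~Riesz's rising sun lemma. For the Hilbert transform, a similar
statement is due to Poltoratski \cite{Po}.

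\begin{lemm}\label{l.sun}
Let $\sigma$ be singular with respect to the Lebesgue measure, and without atoms if $M=[0,1]$.
Then $L\,{\bf 1}_{\{\sigma^*>L\}}\,dx\to\sigma$ weakly as $L\to+\infty$.
\end{lemm}
\begin{demo}
Let $H$ be a right-continuous non-decreasing function on $\RR$ with
$H(y)-H(x)=\sigma((x,y])$. It is upper semi-continuous. For $L>\sigma(M)$, put
\[ H_L(x)=\max_{t\ge0}\bigl(H(x+t)-Lt\bigr). \]
This function is non-decreasing, and $H_L(x)-Lx=\max_{y\ge x}(H(y)-Ly)$ is non-increasing. So
$H_L$ is Lipschitz. The set $\{\sigma^*>L\}=\{H_L>H\}$ is open, and $H_L(x)-Lx$ is locally
constant on it. Outside this set, $H_L-H$ attains its minimum $0$, so that $H_L'=H'=0$ at almost
every point. Hence $dH_L=L\,{\bf 1}_{\{\sigma^*>L\}}\,dx$.

For $y-x\ge r>0$ one has
\begin{equation}\label{e.local}
\sigma((x,y])\le\sigma(M)(1+1/r)(y-x).
\end{equation}
Thus $H(x)\le H_L(x)\le H(x+r)$ for large $L$, and $H_L\to H$ pointwise and boundedly on compact
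sets. On the circle, this gives the weak convergence. On the segment it does too, because $H$ is
then continuous.
\end{demo}

\subsection{Proof of Proposition~\ref{p.approx}}

We may assume that $\nu$ is a probability measure. Put $c=b-a$, and let $\cK$ be the set of Borel
functions, bounded away from $0$ and $\infty$, which satisfy $(K_{c,\theta})$ $\nu$-almost
everywhere. By Corollary~\ref{c.continuous}, it is enough to show that $\mu$ lies in the weak
closure of $\{f\nu: f\in\cK\}$.

\subsubsection*{First assume that $\nu$ is the Lebesgue measure}

Each $s\in S$ is then bi-Lipschitz, with $|\log Ds-a(s,\cdot)|\le\eta$ almost everywhere. In the
Lebesgue decomposition $\mu=\varrho\,dx+\sigma$, both terms are $(b,S,\eta)$-conformal. Since
$\cK$ is stable under sums, we can treat them separately.

Almost everywhere, $\varrho(sx)Ds(x)\ge e^{b(s,x)-\eta}\varrho(x)$. Thus $\varrho$ satisfies
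$(K_{c,\theta})$. So do the constants, and therefore $\max(\min(\varrho,L),1/L)$ belongs to $\cK$.
It tends to $\varrho$ in $L^1$ as $L\to+\infty$.

For the singular part, take $\varepsilon>0$ with $2\eta+2\varepsilon\le\theta$. Take $r\in(0,1)$
such that the functions $a(s,\cdot)$ and $b(s,\cdot)$ vary by at most $\varepsilon$ on arcs of
length $r$. Fix $L_0>\sigma(M)(1+1/r)$. If $\sigma^*(x)>L_0$, then by \eqref{e.local} the supremum
defining $\sigma^*(x)$ can be restricted to arcs $I=(x,y]$ of $M$ of length less than $r$. For
such an arc,
\[ \sigma(sI)\ge e^{b(s,x)-\eta-\varepsilon}\sigma(I)\qquad\mbox{and}\qquad
|sI|\le e^{a(s,x)+\eta+\varepsilon}|I|. \]
Hence $\sigma^*(sx)\ge e^{c(s,x)-\theta}\sigma^*(x)$ whenever $\sigma^*(x)>L_0$. As
$c(s,x)-\theta\le0$, it follows that $\max(\sigma^*,L_0)$ satisfies $(K_{c,\theta})$ everywhere.
So, for $L>L_0$, the set $\cK$ contains
\[ f_L=\frac{\min(\max(\sigma^*,L_0),L)}{\log(L/L_0)}
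=\frac{L_0}{\log(L/L_0)}+\frac1{\log(L/L_0)}\int_{L_0}^L
\lambda\,{\bf 1}_{\{\sigma^*>\lambda\}}\,\frac{d\lambda}\lambda . \]
The first term tends to $0$ as $L\to+\infty$. The second one is a logarithmic mean of the
densities of Lemma~\ref{l.sun}. Therefore $f_L\,dx\to\sigma$.

\subsubsection*{Now consider an arbitrary $\nu$}

As $\nu$ has full support, there is a continuous monotone surjection $\pi\colon M\to M$ with
$\pi_*\Leb=\nu$. The fibers over the atoms of $\nu$ are arcs, and the other fibers are points. The
group $\langle S\rangle$ permutes the atoms. Its action lifts through $\pi$ to a unique action by
homeomorphisms which are affine on these arcs. For the lifted action, $\Leb$ is
$(a\circ\pi,S,\eta)$-conformal. Let $\hat\mu$ be the lift of $\mu$ which is proportional to the
Lebesgue measure on each of these arcs. It is $(b\circ\pi,S,\eta)$-conformal, and it has no atoms
if $\mu$ has none.

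The first case gives functions $\hat f_n$, bounded away from $0$ and $\infty$ and satisfying
$(K_{c\circ\pi,\theta})$ almost everywhere, with $\hat f_n\,dx\to\hat\mu$. Let $f_n(x)$ be the
mean of $\hat f_n$ on $\pi^{-1}(x)$. The lifted maps are affine on the fibers and $c\circ\pi$ is
constant on them, so $f_n\in\cK$. Finally $f_n\nu=\pi_*(\hat f_n\,dx)\to\mu$. \hfill$\Box$

\section{Limits of conjugates: proof of Theorems~\ref{t.main} and \ref{t.distance}}

We return to a semi-conjugacy $\phi$ from $\rho_0$ to $\rho_1$, with the notation
\eqref{e.cocycles}.

\begin{lemm}\label{l.conjugacy}
For every $\theta>[c]_S$, the map $\phi$ is a uniform limit of diffeomorphisms
$h\in Diff^1_+(M)$ such that $\|c-\delta\log Dh\|_S\le\theta$.
\end{lemm}
\begin{demo}
Choose $\psi$ with $\|c-\delta\psi\|_S<\theta$. The measure $\nu=e^\psi dx$ is
$(c_0+\delta\psi)$-conformal. The probability measure $\mu=d\phi$ has no atoms, and it is
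$c_1$-conformal because $\phi_*\mu=\Leb$. Proposition~\ref{p.approx} gives $u_n$ with
$\|c-\delta(\psi+u_n)\|_S\le\theta$ and $e^{\psi+u_n}dx\to\mu$. Set
\[ h_n(x)=\phi(0)+\frac{\int_0^xe^{\psi+u_n}}{\int_0^1e^{\psi+u_n}}. \]
Since $\mu$ has no atoms, $h_n\to\phi$ uniformly.
\end{demo}

\begin{demo}[Proof of Theorem~\ref{t.distance}]
By the chain rule, for $g\in G$ and $h\in Diff^1_+(M)$,
\begin{multline}\label{e.chain}
\bigl(\log D(h\rho_0(g)h^{-1})-\log D\rho_1(g)\bigr)(h(x))\\
=(\delta\log Dh-c)(g,x)+\log D\rho_1(g)(\phi(x))-\log D\rho_1(g)(h(x)).
\end{multline}
The last difference tends uniformly to $0$ as $h\to\phi$. So the lower limit in the theorem is
that of $\|c-\delta\log Dh\|_S$. It is at least $[c]_S$ by definition, and at most $[c]_S$ by
Lemma~\ref{l.conjugacy}. Proposition~\ref{p.livsic} concludes.
\end{demo}

\begin{demo}[Proof of Theorem~\ref{t.main}]
Item 3 implies item 2, and item 2 implies item 1 by Theorem~\ref{t.distance}. Assume item 1, and
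let $(S_n)$ be an increasing sequence exhausting $G$. By Proposition~\ref{p.livsic} and
Lemma~\ref{l.conjugacy}, there are $h_n\to\phi$ with $\|c-\delta\log Dh_n\|_{S_n}\le1/n$. For
$t\in[n,n+1]$, put
\[ h_t=(n+1-t)h_n+(t-n)h_{n+1}. \]
On the circle, we use lifts converging to a fixed lift of $\phi$. Then $h_t\to\phi$ uniformly.
Condition $(K_{c,1/n})$ for the set $S_n$ is convex and holds for $Dh_n$ and $Dh_{n+1}$, so it
holds for $Dh_t$. By \eqref{e.chain}, the derivatives of $h_t\rho_0(g)h_t^{-1}$ converge uniformly
to that of $\rho_1(g)$. The maps themselves converge too, because $h_t\rho_0(g)$ and
$\rho_1(g)h_t$ have the same uniform limit.
\end{demo}

\begin{demo}[Proof of Corollary~\ref{c.minimal}]
The condition is sufficient by Theorem~\ref{t.main}. Conversely, assume
$h_n\rho_0h_n^{-1}\to\rho_1$. If $(h_n)$ is not equicontinuous, then along a subsequence there
are arcs $I_n$, with $|I_n|\to0$, such that $h_n(I_n)$ contains a fixed open arc $J$. By
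minimality, finitely many arcs $\rho_1(g_i)J$ cover the circle. For large $n$, so do the arcs
$h_n\rho_0(g_i)h_n^{-1}J$, and hence the arcs $\rho_0(g_i)I_n$. This is absurd, since their
lengths tend to $0$.

So a subsequence of $(h_n)$ converges uniformly to a semi-conjugacy $\phi$, which preserves the
multipliers by Theorem~\ref{t.main}. The set where $\phi$ is locally constant is open, invariant,
and is not the whole circle. If $\rho_0$ is minimal it is empty, and $\phi$ is a homeomorphism.
The last assertion follows by applying Theorem~\ref{t.main} to $\phi$ and to $\phi^{-1}$.
\end{demo}

\section{Realisation of cocycles}

\subsection{Conformal measures with small atoms}

For a minimal action, a conformal measure has full support, because its support is invariant. We
first show that its atoms can be broken up, at the price of a small error in conformality.

\begin{lemm}\label{l.atoms}
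Let $\tau$ be a minimal action on the circle, and assume that there is a $c$-conformal probability
measure $\mu$. For every $S$ and all $\eta,\varepsilon>0$, there is a $(c,S,\eta)$-conformal
probability measure whose atoms have mass at most $\varepsilon$.
\end{lemm}
\begin{demo}
The non-atomic part of $\mu$ is conformal, and so is the restriction of $\mu$ to an orbit. We may
thus assume that $\mu$ is carried by one orbit $O=Gx_0$. It is enough to find
$(c,S,\eta)$-conformal probability measures $\mu_k$ on $O$ with $\mu_k(\{x\})\to0$ for each $x$.
Indeed, along a subsequence they are almost entirely carried by disjoint finite sets, and the
mean of many of them has small atoms.

If $O$ consists of infinitely many $\langle S\rangle$-orbits, take the normalized restrictions of
$\mu$ to these orbits. Otherwise, enlarge $S$ so that $\langle S\rangle$ is transitive on $O$. Let
$d(x)$ be the least length of a word sending $x_0$ to $x$, and let $\mu_k$ be the normalization of
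$e^{\eta\min(d,k)}\mu$. It is $(c,S,\eta)$-conformal, since $|d(sx)-d(x)|\le1$. It has the required
property provided that $A=\int e^{\eta d}\,d\mu$ is infinite.

Assume that $A<\infty$, and put $m_0=\mu(\{x_0\})>0$. Choose $0<r<m_0$ such that each
$c(s,\cdot)$ varies by at most $\eta/2$ on the closure of any arc of $\mu$-measure at most $r$.
Let $y$ minimize $d$ among the points of $O$ in a small open arc with left endpoint $x_0$. As $O$
is dense, $k=d(y)$ can be made arbitrarily large. The arc $I=(x_0,y]$ satisfies
\[ \mu(I)\le\mu(\{d\ge k\})\le Ae^{-\eta k}. \]
Choose a word $s_k\cdots s_1$ sending $y$ to $x_0$, and put $w_j=s_j\cdots s_1$. Then
$\mu(w_kI)\ge m_0>r$. Let $j\le k$ be the first index with $\mu(w_jI)>r$. Since
$e^{c(w_j,x_0)}=\mu(\{w_jx_0\})/m_0\le1/m_0$, we get
\[ r<\mu(w_jI)\le e^{c(w_j,x_0)+j\eta/2}\mu(I)\le\frac A{m_0}\,e^{-\eta k/2}. \]
This is impossible for large $k$.
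\end{demo}

\subsection{Proof of Theorem~\ref{t.realisation}}

Assume that $c$ is equivalent to $c_\phi$, and choose $\psi$ with
$\|c-c_\phi-\delta\psi\|_S\le\eta$. The measure $e^\psi d\phi$ is $(c,S,\eta)$-conformal, has no
atoms, and has full support. After normalization, a weak limit of such measures, as $\eta\to0$ and
$S$ exhausts $G$, is $c$-conformal. So both conditions are necessary.

For the converse, let $(S_k)$ be an increasing sequence exhausting $G$. We choose
$(c,S_k,2^{-k})$-conformal probability measures $\xi_k$ as follows.
\begin{itemize}
\item In case 1, they have no atoms and have full support.
\item In case 2, their atoms have mass at most $2^{-k}$ (Lemma~\ref{l.atoms}). Passing to a
subsequence, we assume that they converge to a measure $\xi$. It is $c$-conformal, and hence has
full support.
\end{itemize}
Let $\cU_n$ be the set of probability measures whose atoms have mass less than $1/n$, and which
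give positive mass to each arc $(j/n,(j+1)/n)$. It is open in the weak topology. We construct by
induction $\psi_n\in C(M)$ and $k_n\ge n$ such that
\[ \nu_n=e^{\psi_n}\xi_{k_n}\in\cU_n\qquad\mbox{and}\qquad
\|\delta\psi_{n+1}-\delta\psi_n\|_{S_n}\le3\cdot2^{-n}, \]
with $\nu_{n+1}$ as close to $\nu_n$ as we wish. Start with $\psi_1=0$ and $k_1$ large.

Given $\nu_n$, put $\xi'=\xi_{n+1}$ in case 1 and $\xi'=\xi$ in case 2. Both $e^{\psi_n}\xi'$ and
$\nu_n$ are $(c+\delta\psi_n,S_n,2^{-n})$-conformal, and the former has full support.
Proposition~\ref{p.approx} gives $u\in C(M)$, with $\|\delta u\|_{S_n}\le3\cdot2^{-n}$, such that
$e^{\psi_n+u}\xi'$ is very close to $\nu_n$. In case 1, take $k_{n+1}=n+1$. In case 2, take
$k_{n+1}$ so large that $e^{\psi_n+u}\xi_{k_{n+1}}$ is still very close to $\nu_n$, and that its
normalization belongs to $\cU_{n+1}$. Let $\psi_{n+1}$ be $\psi_n+u$ plus the normalizing
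constant. This completes the induction.

If the steps are small enough, $\nu_n$ converges to a measure $\nu\in\bigcap_n\cU_n$. It has no
atoms and has full support. The cocycles $c+\delta\psi_n$ converge, uniformly for each $g$, to a
cocycle $c'$ equivalent to $c$. By Remark~\ref{r.conformal}, $\nu$ is $c'$-conformal, and $c'$ is
the cocycle of a $C^1$-structure. \hfill$\Box$

\section{Paths of actions: proof of Theorem~\ref{t.path}}

Let $S$ generate $G$. Let $\rho_0$ be minimal, and let $\phi_1$ be a topological conjugacy from
$\rho_0$ to $\rho_1$. We work over $\tau=\rho_0$, with $c_0,c_1$ as in \eqref{e.cocycles}. The
measures $\Leb$ and $\mu_1=d\phi_1$ are respectively $c_0$-conformal and $c_1$-conformal.

\subsection{A path of realisable cocycles}

The segment joining $c_0$ to $c_1$ need not consist of realisable cocycles. We bend it by using a
critical exponent, following the idea of Patterson's construction \cite{Pa} and of Burger's
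Manhattan curve \cite{Bu}.

\begin{lemm}\label{l.curve}
There is a $1$-Lipschitz function $\beta\colon[0,1]\to\RR$, with $\beta(0)=\beta(1)=0$, such that
every cocycle $c_t=(1-t+\beta(t))c_0+(t+\beta(t))c_1$ is realisable.
\end{lemm}
\begin{demo}
Parametrize the arcs $[x,x+r]$ by $(x,r)\in\SS^1\times(0,1)$. For $p,q\in\RR$, put
\[ W_{p,q}(x,r)=r^p\,\mu_1([x,x+r])^q,\qquad Z(p,q)=\int W_{p,q}\,\frac{dx\,dr}{r^2}. \]
The function $Z$ is non-increasing in each variable. Since $\int\mu_1([x,x+r])\,dx=r$, we have
$Z(1,0)=Z(0,1)=\infty$, whereas $Z(1+\varepsilon,0)$ and $Z(\varepsilon,1)$ are finite for
$\varepsilon>0$. Hence
\[ \beta(t)=\inf\{\beta\in\RR: Z(1-t+\beta,t+\beta)<\infty\} \]
vanishes at $0$ and $1$. By monotonicity of $Z$, it is finite and $1$-Lipschitz.

Fix $t$ and $\varepsilon>0$. Let $W^\pm$ be the function $W_{p,q}$ for
$(p,q)=(1-t+\beta(t)\pm\varepsilon,\ t+\beta(t)\pm\varepsilon)$, and put
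$V_N=\min(W^-,NW^+)$. The measure $V_N\,dx\,dr/r^2$ is finite. Its mass tends to infinity with
$N$, but its mass on each set $\{r\ge r_0\}$, $r_0>0$, stays bounded. Normalize it, project it to
the variable $x$, and let $\nu$ be a weak limit as $N\to\infty$.

An element $s\in S$ acts on arcs by $(x,r)\mapsto(sx,s(x+r)-s(x))$, with Jacobian
$Ds(x)Ds(x+r)$. As $r\to0$, uniformly in $x$:
\begin{itemize}
\item it multiplies $dx\,dr/r^2$ by a factor tending to $1$;
\item it multiplies $W_{p,q}$ by a factor tending to $e^{pc_0(s,x)+qc_1(s,x)}$.
\end{itemize}
The factor by which it multiplies $V_N$ lies between the factors for $W^-$ and $W^+$. Since the
normalized measures concentrate near $r=0$, the limit $\nu$ is $(c_t,S,\eta)$-conformal with
$\eta=\varepsilon\|c_0+c_1\|_S$. Letting $\varepsilon\to0$, we get a $c_t$-conformal probability
measure. Theorem~\ref{t.realisation} concludes.
\end{demo}

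\subsection{Lifting the path}

Let $X$ be the set of pairs $(t,\phi)$, where $t\in[0,1]$ and $\phi$ is a lift to $\RR$ of a
$C^1$-structure such that $c_\phi$ is equivalent to $c_t$. We give it the distance
\[ |t-t'|+\|c_\phi-c_{\phi'}\|_S+\|\phi-\phi'\|_\infty+\|\phi^{-1}-\phi'^{-1}\|_\infty . \]
By Remark~\ref{r.conformal}, $X$ is complete. The map $(t,\phi)\mapsto\phi\tau\phi^{-1}$ from $X$
to $\cR(G,\SS^1)$ is continuous, and it sends $(0,id)$ and $(1,\phi_1)$ to $\rho_0$ and $\rho_1$.
So it is enough to show that $X$ is path-connected. Lemma~\ref{l.conjugacy} can be restated as
follows.
\begin{itemize}
\item[$(*)$] If $\phi,\phi'$ are $C^1$-structures and $\theta>[c_\phi-c_{\phi'}]_S$, there are
$C^1$-diffeomorphisms $h$ with $h\phi$ arbitrarily close to $\phi'$ and
$\|c_{h\phi}-c_{\phi'}\|_S\le\theta$.
\end{itemize}
Let $L$ be a Lipschitz constant of $t\mapsto c_t$ for the norm $\|\cdot\|_S$.

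\begin{lemm}\label{l.chains}
Let $(t,\phi)$ and $(t',\phi')$ be points of $X$ at distance $D>0$. For every $\varepsilon>0$,
they are joined by a finite chain in $X$, with steps at most $\varepsilon$, which stays within
distance $(2L+6)D$ of $(t,\phi)$.
\end{lemm}
\begin{demo}
Cut the segment from $t$ to $t'$ into $N$ equal parts, at points $t_0=t,\dots,t_N=t'$. Each
$c_{t_i}$ is realisable. Starting from $\chi_0=\phi$ and applying $(*)$ at each step, we find
points $(t_i,\chi_i)\in X$ with consecutive distances at most $(L+2)D/N$. This is less than
$\varepsilon$ if $N$ is large. These points lie within $(L+2)D$ of $(t,\phi)$.

The cocycles of $\chi_N$ and $\phi'$ are equivalent. By $(*)$, there is $h$ such that
$(t',h\chi_N)$ is within $\min(\varepsilon,D)$ of $(t',\phi')$, and so within $(L+4)D$ of
$(t',\chi_N)$. Put $h_z=(1-z)\,id+zh$ for $z\in[0,1]$. Then $(t',h_z\chi_N)$ is a continuous path
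in $X$. By convexity of the conditions $(K_{0,\theta})$, one has
$\|c_{h_z\chi_N}-c_{\chi_N}\|_S\le\|c_{h\chi_N}-c_{\chi_N}\|_S$. Moreover $h_z\chi_N$ lies
pointwise between $\chi_N$ and $h\chi_N$, and the same holds for the inverses. So this path stays
within $(L+4)D$ of $(t',\chi_N)$. Sampling it finely completes the chain.
\end{demo}

Join two points of $X$ by a chain with steps at most $1/2$. Replace each step by a chain with steps
at most $1/4$ given by Lemma~\ref{l.chains}, and so on. Parametrize these chains by nested
subdivisions of $[0,1]$ whose mesh tends to $0$. All the points inserted after stage $n$ within
one step of that stage lie within $O(2^{-n})$ of its origin. As $X$ is complete, the chains
converge to a continuous path. This proves Theorem~\ref{t.path}. \hfill$\Box$

\section{Generic actions: proof of Theorem~\ref{t.generic}}

We write $\cR=\cR(G,\SS^1)$. For an open arc $J$, let $U_J$ be the set of actions for which
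finitely many images of $J$ cover the circle. It is open. An action without finite orbit belongs
to $U_J$ if and only if $J$ meets its minimal set. The minimal actions are those which lie in
$U_J$ for every arc $J$ with rational endpoints.

\subsection{Minimal actions}

Fix a distance defining the weak topology on probability measures. Let $\cC(\rho)$ be the compact
set of probability measures which are conformal for $\log D\rho$. Let $\cO_k$ be the set of
actions $\rho$ such that every element of $\cC(\rho)$ is at distance less than $1/k$ from $\Leb$.
If $\rho_n\to\rho$, any weak limit of measures $\nu_n\in\cC(\rho_n)$ lies in $\cC(\rho)$. Hence
$\cO_k$ is open.

\begin{lemm}\label{l.unique}
Every minimal $C^1$-action $\rho$ is a limit of conjugates of $\rho$ which belong to $\cO_k$.
\end{lemm}
\begin{demo}
Write $\cC=\cC(\rho)$. Fix $S$, $\theta>0$, and continuous functions
$\chi_1=1,\chi_2,\dots,\chi_m$ on the circle. Let $\cK$ be the convex cone of positive continuous
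functions $f$ with $\|\delta\log f\|_S\le\theta$. Define
\[ T\colon\cK\to C(\cC,\RR^m),\qquad Tf(\xi)=\Bigl(\int\chi_jf\,d\xi\Bigr)_{j\le m}. \]

\begin{clai}
The constant map $y=(\int\chi_j\,dx)_{j\le m}$ lies in the uniform closure of $T\cK$.
\end{clai}
\begin{demo}
By the Hahn--Banach theorem, it is enough to show that $P(y)$ lies in the closure of $P(T\cK)$,
for every non-zero continuous linear form $P$. Such a form is given by signed measures
$P_1,\dots,P_m$ on $\cC$. Put
\[ \nu_j=\int_\cC\xi\,dP_j(\xi),\qquad\nu=\sum_j\int_\cC\xi\,d|P_j|(\xi). \]
The measure $\nu$ is conformal, and $\nu_j=\gamma_j\nu$ with $|\gamma_j|\le1$. The measures
$\nu_j$ and $\nu$ are transformed by $G$ with the same factors. As $G$ is countable, we can choose
the Borel functions $\gamma_j$ to be $G$-invariant. We have
\[ P(Tf)=\sum_j\int\chi_j\gamma_jf\,d\nu,\qquad P(y)=\sum_j\int\gamma_j\,d\nu\int\chi_j\,dx. \]

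Given $\varepsilon>0$, cut the circle into finitely many invariant Borel sets $A_i$ on which every
$\gamma_j$ varies by at most $\varepsilon$. If $\nu(A_i)>0$, the measure $\nu|_{A_i}$ is
conformal, and has full support by minimality. Proposition~\ref{p.approx}, with $a=b=\log D\rho$,
gives $f_{i,n}\in\cK$ such that $f_{i,n}\,\nu|_{A_i}\to\nu(A_i)\Leb$. Let $f_n$ be equal to
$f_{i,n}$ on $A_i$, and to $1$ on the sets $A_i$ of zero measure. Then
\[ \limsup_{n\to\infty}\Bigl|\sum_j\int\chi_j\gamma_jf_n\,d\nu-P(y)\Bigr|
\le2\varepsilon\,\nu(\SS^1)\sum_j\|\chi_j\|_\infty . \]
Since the $A_i$ are invariant, $f_n$ satisfies $(K_{0,\theta})$. By Corollary~\ref{c.continuous},
it is a limit in $L^1(\nu)$ of elements of $\cK$. The claim follows.
\end{demo}

As the $\chi_j$ are arbitrary, there is $f\in\cK$ such that all the measures $f\xi$, $\xi\in\cC$,
are as close to $\Leb$ as we wish. This applies in particular to $\xi=\Leb$. So
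$h(x)=\int_0^xf/\int_0^1f$ is uniformly close to the identity. By \eqref{e.chain}, the conjugate
$h\rho h^{-1}$ is arbitrarily close to $\rho$ if $S$ is large and $\theta$ is small. The elements
of $\cC(h\rho h^{-1})$ are the normalizations of the measures $h_*(f\xi)$, $\xi\in\cC$. They are
all close to $\Leb$.
\end{demo}

Since $\cO_k$ is open, the minimal actions outside $\cO_k$ form a nowhere dense subset of $\cR$.
Thus the minimal actions which are not regular form a meagre set.

Now fix a minimal action $\rho$, and let $Y$ be the closure of its conjugacy class. The sets
$U_J\cap Y$ and $\cO_k\cap Y$ are open and dense in $Y$. By Baire's theorem, regular minimal
actions are dense in $Y$. By Corollary~\ref{c.minimal}, they are conjugate to $\rho$ by
homeomorphisms preserving the multipliers. This proves the theorem for minimal actions.

\subsection{Exceptional minimal sets}

Let $\rho$ have a minimal Cantor set $\Lambda$, and let $\cV$ be an open neighborhood of $\rho$.
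The normalized restriction of $\Leb$ to $\SS^1\setminus\Lambda$ is conformal, has no atoms, and
has full support. By Remark~\ref{r.conformal}, it defines a $C^1$-structure $\phi$ on $\rho$ which
preserves the multipliers, and $\phi(\Lambda)$ has zero measure. Theorem~\ref{t.main}, applied to
$\phi^{-1}$, gives a diffeomorphism $h_0$ such that the action
$\rho'=(h_0\phi)\rho(h_0\phi)^{-1}$ lies in $\cV$. This action is regular, which proves the second
assertion of the theorem for $\rho$.

Apply Theorem~\ref{t.main} again, to the conjugacy $h_0\phi$. It gives diffeomorphisms $h$ with
$h\rho h^{-1}\in\cV$, such that $h(\Lambda)$ lies in an arbitrarily small neighborhood of the
compact null set $h_0\phi(\Lambda)$. So $\Leb(h(\Lambda))$ can be made arbitrarily small.

Let $\cN$ be the union of the boundaries of the open sets $U_J$, over the arcs $J$ with rational
endpoints. It is meagre. Let $\cB_k$ be the set of actions outside $\cN$ which have a minimal
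Cantor set of measure at least $1/k$. It remains to show that $\cB_k$ is nowhere dense.

Let $\cV$ be an open set containing some $\rho\in\cB_k$, with minimal set $\Lambda$. Choose $h$ as
above, with $\Leb(h(\Lambda))<1/k$. Choose finitely many open arcs $J_i$, with rational endpoints
and disjoint from $\Lambda$, such that $\bigcup_ih(J_i)$ has measure greater than $1-1/k$. The
action $\rho$ lies neither in $U_{J_i}$ nor in its boundary. Conjugacy by $h$ is a homeomorphism
of $\cR$, so $h\rho h^{-1}$ is outside the closure of $U_{h(J_i)}$. Therefore
\[ \cV\setminus\bigcup_i\overline{U_{h(J_i)}} \]
is a non-empty open set. For an action without finite orbit in this set, the minimal set avoids
all the arcs $h(J_i)$, and has measure less than $1/k$. So this open set is disjoint from
$\cB_k$, which ends the proof of Theorem~\ref{t.generic}. \hfill$\Box$

\begin{thebibliography}{KMST}

\bibitem[BF]{BF} C. Bonatti and \'E. Farinelli, \emph{Centralizers of $C^1$-contractions of the
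half line}, Groups Geom. Dyn. 9 (2015), 831--889.

\bibitem[BG]{BG} C. Bonatti and N. Guelman, \emph{Smooth conjugacy classes of circle
diffeomorphisms with irrational rotation number}, Fund. Math. 227 (2014).

\bibitem[Bo]{Bo} R. Bowen, \emph{A horseshoe with positive measure}, Invent. Math. 29 (1975).

\bibitem[Bu]{Bu} M. Burger, \emph{Intersection, the Manhattan curve, and Patterson--Sullivan
theory in rank 2}, Internat. Math. Res. Notices (1993).

\bibitem[DKN]{DKN} B. Deroin, V. Kleptsyn and A. Navas, \emph{Sur la dynamique unidimensionnelle
en r\'egularit\'e interm\'ediaire}, Acta Math. 199 (2007), 199--262.

\bibitem[EN]{EN} H. Eynard-Bontemps and A. Navas, \emph{How (not) to prove (un)distortion for
diffeomorphisms of one-manifolds}, arXiv:2607.04001.

\bibitem[Fa]{Fa} \'E. Farinelli, \emph{Conjugacy classes of diffeomorphisms of the interval in
$C^1$-regularity}, Fund. Math. 237 (2017), arXiv:1208.4771.

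\bibitem[Gh]{Gh} \'E. Ghys, \emph{Groups acting on the circle}, Enseign. Math. 47 (2001).

\bibitem[HL]{HL} S. Hurder and R. Langevin, \emph{Dynamics and the Godbillon--Vey class of $C^1$
foliations}, J. Math. Soc. Japan 70 (2018).

\bibitem[Ka]{Ka} A. Katok, \emph{Lyapunov exponents, entropy and periodic orbits for
diffeomorphisms}, Publ. Math. IH\'ES 51 (1980).

\bibitem[KMST]{KMST} S.-h. Kim, N. Matte Bon, M. de la Salle and M. Triestino,
\emph{Subexponential growth and $C^1$ actions on one-manifolds}, arXiv:2410.02614.

\bibitem[KM]{KM} H. Kodama and S. Matsumoto, \emph{Minimal $C^1$-diffeomorphisms of the circle
which admit measurable fundamental domains}, Proc. Amer. Math. Soc. 141 (2013).

\bibitem[Na1]{Na1} A. Navas, \emph{Sur les rapprochements par conjugaison en dimension 1 et classe
$C^1$}, Compos. Math. 150 (2014).

\bibitem[Na2]{Na2} A. Navas, \emph{Group actions on 1-manifolds: a list of very concrete open
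questions}, Proceedings of the ICM 2018, arXiv:1712.06462.

\bibitem[Pa]{Pa} S. J. Patterson, \emph{The limit set of a Fuchsian group}, Acta Math. 136 (1976).

\bibitem[Po]{Po} A. Poltoratski, \emph{On the distributions of boundary values of Cauchy
integrals}, Proc. Amer. Math. Soc. 124 (1996).

\bibitem[Qu]{Qu} A. Quas, \emph{Most expanding maps have no absolutely continuous invariant
measure}, Studia Math. 134 (1999).

\bibitem[SS]{SS} M. Shub and D. Sullivan, \emph{Expanding endomorphisms of the circle revisited},
Ergodic Theory Dynam. Systems 5 (1985).

\end{thebibliography}

\end{document}
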